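\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\md}{\mathrm d}
\newcommand{\s}{\sigma}
\newcommand{\e}{\epsilon}
\renewcommand{\d}{\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Ric}{\mathrm{Ric}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\title[Non-linear superradiance]{Non-linear superradiance in the Kerr and Kerr-de Sitter spacetimes: instability and saturation}
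\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subextremal Kerr or Kerr-de Sitter black hole is non-linearly unstable as a solution of the Einstein--Klein--Gordon system whenever the Klein--Gordon equation has a growing mode, and that such modes do occur with a positive cosmological constant.
For an axion field on a fixed Kerr-de Sitter background, we then show that the instability saturates: all solutions have bounded energy and, for every unstable mass outside a discrete set, there is a smooth time-periodic solution which extracts angular momentum from the black hole at a constant rate.
This holds in the full subextremal range and involves no small parameter.
The main tool is the Fredholm theory of Petersen and Vasy in a rotating frame, whose angular velocity we treat as an unknown.
\end{abstract}

\maketitle
\tableofcontents

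\section{Introduction}

A rotating black hole amplifies waves in a certain range of frequencies, an effect known as \emph{superradiance}.
A massive field can in addition be held in orbit around the black hole, in which case the amplification repeats itself and the field grows exponentially.
This version of the \emph{black hole bomb} of Press and Teukolsky \cite{PT72} was predicted in \cite{DDR76,D80}.
Shlapentokh-Rothman \cite{SR14} proved it for the Klein--Gordon equation on every rotating subextremal Kerr spacetime, for an open set of masses.
The vacuum theory is very different.
There, Kerr black holes are non-linearly stable in the full subextremal range \cite{H26a,Sz26}, and Kerr-de Sitter black holes are so for slow rotation \cite{HV18} and, conditionally on mode stability, in general \cite{HPV25}.

The result of \cite{SR14} is linear, and it raises two non-linear questions.
The first is whether the instability survives the coupling to Einstein's equation.
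Chodosh and Shlapentokh-Rothman \cite{CSR17} constructed stationary black holes with a complex time-periodic scalar field, bifurcating from Kerr.
These rule out asymptotic stability, but they stay close to Kerr for all time.
That arbitrarily small perturbations can reach a fixed size has been observed numerically, see \cite{EP17} for vector fields, but to our knowledge it has not been proved.

The second question is what becomes of the growth when the field is real and self-interacting, the standard example being the axion \cite{AD11}.
The scenarios discussed in the physics literature include a violent collapse \cite{YK12} and a steady state in which radiation balances the amplification \cite{BGLS21,OTT22}.
A steady state with a single pattern speed is a rigidly rotating wave.
The difficulty in constructing one is that the non-linearity couples all harmonics, so one has to solve an equation of mixed type, with an unknown angular velocity.

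For a cosmological constant $\Lambda>0$, even the existence of growing modes was open.
Hintz \cite{H26b} recently excluded them for squared masses in $[0,\sqrt2\Lambda]$, and remarked that some restriction on the mass is likely to be necessary.
For charged fields on charged black holes, growing modes of a different origin were found in \cite{BH21}.

In this paper we show that a restriction is indeed necessary, answer the first question for all $\Lambda\geq0$, and construct the steady states for $\Lambda>0$.
Our starting point is an idea of Petersen and Vasy \cite{PV25}: one should reduce the wave operator along the Killing vector field
\[
  \d_t+\frac{a}{r_0^2+a^2}\d_\phi,
\]
with $r_0$ between the horizons, since no lightlike geodesic orthogonal to it is trapped.
The reduced operator is then Fredholm.
One value of $r_0$ is used in \cite{PV25}, and all values up to and including the horizons are treated in \cite{PV24}.
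We show that every non-axisymmetric rotating wave, linear or not, is invariant under one of these vector fields, with $r_0$ strictly between the horizons.
Letting $r_0$ be an unknown, we obtain a compact fixed point problem without small divisors, and a topological invariant of this problem counts the growing modes.

The same Fredholm theory lets us solve the linearized Einstein equation with conserved sources.
This leads to the non-linear instability, without any use of mode stability for gravitational perturbations or of constraint damping.

\subsection{Kerr and Kerr-de Sitter spacetimes}

Fix $\Lambda\geq0$, $M>0$ and $a>0$, and put
\[
  \mu(r):=(r^2+a^2)\Big(1-\frac{\Lambda r^2}3\Big)-2Mr .
\]
For $\Lambda>0$, the parameters are \emph{subextremal} if $\mu$ has four distinct real roots $r_-<r_C<r_e<r_c$.
For $\Lambda=0$, they are subextremal if $a<M$. The roots are then $r_C<r_e$, and we set $r_c:=\infty$.
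Let
\begin{gather*}
  b:=1+\frac{\Lambda a^2}3,\qquad c:=1+\frac{\Lambda a^2}3\cos^2\theta,\qquad \varrho^2:=r^2+a^2\cos^2\theta,\\
  Z:=b\big((r^2+a^2)\d_t+a\d_\phi\big).
\end{gather*}
In the \emph{exterior} $\R_t\times(r_e,r_c)_r\times S^2_{\phi,\theta}$, the metric $g_0$ is determined by
\begin{equation}\label{eq:metric}
  \varrho^2g_0^{-1}=\mu\,\d_r^2-\frac1\mu Z^2+c\,\d_\theta^2+\frac{b^2}{c\sin^2\theta}\big(a\sin^2\theta\,\d_t+\d_\phi\big)^2 .
\end{equation}
Its volume density is a constant multiple of $\varrho^2\sin\theta$.
We write $\Box=\nabla^\alpha\nabla_\alpha$ for its wave operator.

To cross the future horizons we use, as in \cite{PV25}, the coordinates
\[
  t_*:=t-\Phi(r),\quad \phi_*:=\phi-\Psi(r),\qquad \Phi'=b\frac{r^2+a^2}{\mu}f,\quad \Psi'=b\frac a\mu f .
\]
Here $f(r)$ is smooth with $f(r_e)=-1$, and is chosen so that $\md t_*$ is timelike.
If $\Lambda>0$ we require $f(r_c)=1$, and if $\Lambda=0$ we require $f=\Phi=\Psi=0$ for large $r$.
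For a small $\delta>0$, the metric extends to
\[
  \M:=\R_{t_*}\times X,\qquad X:=\{r_e-\delta\leq r\leq r_c+\delta\}\subset\R^3 ,
\]
where $(r,\phi_*,\theta)$ are spherical coordinates on $\R^3$.
The boundary of $\M$ is spacelike, and future directed causal curves leave $\M$ through it.
We keep the notation $\d_t,\d_\phi$ for the extended Killing vector fields, and define
\[
  T_\Omega:=\d_t+\Omega\d_\phi,\qquad \Omega_e:=\frac a{r_e^2+a^2},\qquad \Omega_c:=\frac a{r_c^2+a^2}.
\]
Thus $\Omega_c<\Omega_e$ are the angular velocities of the horizons, with $\Omega_c=0$ if $\Lambda=0$.

We let $H^s$ be the space of restrictions to $X$ of elements of $H^s(\R^3)$, and $H^\infty:=\bigcap_sH^s$.
Tensors are measured by their Cartesian components.
If $\Lambda>0$, then $H^\infty=C^\infty(X)$.

\subsection{Main results}

\begin{assumption}\label{ass}\
\begin{itemize}
\item $(\M,g_0)$ is a subextremal Kerr or Kerr-de Sitter spacetime with $a>0$, extended as above.
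\item $V\in C^\infty(\R;\R)$ satisfies $V(0)=V'(0)=0$ and $\nu:=V''(0)>0$.
\end{itemize}
\end{assumption}

The number $\nu$ is the squared mass of the field.
The Klein--Gordon field has $V=\nu u^2/2$, and the axion has $V=\nu(1-\cos u)$.

\subsubsection{Growing modes}

\begin{definition}
Let $z\in\C$.
A \emph{mode} of $\Box-z$, with frequency $\s\in\C$ and azimuthal number $m\in\mathbb Z$, is a non-zero solution of $\Box u=zu$ of the form
\[
  u=e^{-i\s t_*}v,\qquad \d_tv=0,\quad \d_\phi v=imv,\quad v\in H^\infty .
\]
It is called \emph{growing} if $\Im\s>0$.
\end{definition}

By complex conjugation, we may always assume that $m\geq0$.

\begin{thm}[Growing modes]\label{thm:modes}
Let $0<a<M$.
There is a non-empty open set of $\nu>0$, for each of which $\Box-\nu$ has a growing mode for all sufficiently small $\Lambda\geq0$.
\end{thm}

The case $\Lambda=0$ is the theorem of \cite{SR14}, from which we deduce the case $\Lambda>0$ in Section~\ref{sec:modes}.

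\subsubsection{Non-linear instability}

The Einstein--Klein--Gordon system, for a metric $g$ and a real function $\psi$, reads
\begin{equation}\label{eq:EKG}
  \Ric(g)-\Lambda g=\md\psi\otimes\md\psi+V(\psi)g,\qquad \Box_g\psi=V'(\psi).
\end{equation}

\begin{thm}[Non-linear instability]\label{thm:instability}
Let $(\M,g_0)$ and $V$ be as in Assumption~\ref{ass}.
Suppose that $\Box-\nu$ has a growing mode $u_0$ with frequency $\s_0$, and put $\gamma:=\Im\s_0$.
Then \eqref{eq:EKG} has a smooth solution $(g,\psi)$ on $(-\infty,t_0]\times X$, for some $t_0\in\R$, such that
\begin{equation}\label{eq:ancient}
  \|\d_t^l(g-g_0)(t_*)\|_{H^s}+\|\d_t^l(\psi-\Re u_0)(t_*)\|_{H^s}\leq C_{l,s}\,e^{\frac32\gamma t_*}
\end{equation}
for all $l$ and $s$.

In particular, there are $\e_0>0$, a point $x_0\in X$ with $r_e<r(x_0)<r_c$, and smooth solutions $(g^{(n)},\psi^{(n)})$ on $[0,t_n]\times X$, whose Cauchy data at $t_*=0$ converge to those of $(g_0,0)$ in every $H^s$, while
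\[
  |\psi^{(n)}(t_n,x_0)|=\e_0\quad\text{for all }n.
\]
\end{thm}

Since $\psi$ is a scalar which vanishes in vacuum, this growth cannot be removed by changing the coordinates or the black hole parameters.
By Theorem~\ref{thm:modes}, every rotating subextremal Kerr black hole is therefore non-linearly unstable for an open set of masses, and remains so when a small $\Lambda>0$ is added.

\subsubsection{Saturation}

We now fix the background and consider real solutions of
\begin{equation}\label{eq:NLW}
  \Box u=V'(u).
\end{equation}
A \emph{rotating wave} with angular velocity $\Omega\in\R$ is a real solution $u\in C^\infty(\M)$ with
\[
  T_\Omega u=0,\qquad \d_\phi u\not\equiv0 .
\]
It is a function of $(r,\phi_*-\Omega t_*,\theta)$, and hence periodic in time.

\begin{thm}[Saturation]\label{thm:saturation}
Let $(\M,g_0)$ and $V$ be as in Assumption~\ref{ass}, with $\Lambda>0$.
Assume that $V$ is even and that $V'$ and $V''$ are bounded.
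\begin{enumerate}
\item[(a)] There is a constant $C$ such that every smooth solution of \eqref{eq:NLW} on $[0,\infty)\times X$ satisfies
\[
  \limsup_{t\to\infty}\|\md u\|_{L^2([t,t+1]\times X)}\leq C .
\]
\item[(b)] There is a closed discrete set $\mathcal N\subset[0,\infty)$, depending only on the spacetime, with the following property.
If $\nu\notin\mathcal N$ and $\Box-\nu$ has a growing mode with azimuthal number $m$, then $m\neq0$ and \eqref{eq:NLW} has a rotating wave $u$ which changes sign under the rotation by $\pi/m$.
Its angular velocity satisfies $\Omega_c<\Omega<\Omega_e$, and
\begin{equation}\label{eq:flux}
\begin{split}
  &(r_e^2+a^2)(\Omega_e-\Omega)\int_{S^2}|\d_\phi u|^2\Big|_{r=r_e}\\
  &\qquad=(r_c^2+a^2)(\Omega-\Omega_c)\int_{S^2}|\d_\phi u|^2\Big|_{r=r_c}>0 .
\end{split}
\end{equation}
\end{enumerate}
\end{thm}

Part (a) is a short consequence of the linear decay proved in \cite{PV25,H26b}. The substance of the theorem is part (b).
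Up to a positive factor, the two sides of \eqref{eq:flux} are the rates at which angular momentum leaves the black hole and crosses the cosmological horizon.
The mass need not be near the threshold of instability.
Since the set of $\nu$ with a growing mode is open, Theorem~\ref{thm:modes} shows that part (b) applies to the sine-Gordon equation $\Box u=\nu\sin u$ for a non-empty open set of $\nu$, whenever $0<a<M$ and $\Lambda$ is small.

\begin{remark}
We do not determine the fate of the solutions in Theorem~\ref{thm:instability} after the time $t_0$.
Nor do we prove that the rotating waves are stable, or that they exist for $\Lambda=0$.
\end{remark}

\section{The rotating frames}\label{sec:frames}

This section collects the linear theory, most of which is taken from \cite{V13,PV25,PV24}.
We identify $T_\Omega$-invariant fields with their restrictions to $t_*=0$.
Define
\begin{gather*}
  k(r):=b\big(\Omega(r^2+a^2)-a\big),\qquad F:=\frac{k^2}\mu,\\
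  A:=-\frac1{\sin\theta}\d_\theta\, c\sin\theta\,\d_\theta-\frac{b^2(1-a\Omega\sin^2\theta)^2}{c\sin^2\theta}\d_\phi^2 .
\end{gather*}
The operator $A$ has smooth coefficients on $S^2$, is symmetric and non-negative, and commutes with $\d_\phi$.
On $T_\Omega$-invariant functions we have $Z=-k\d_\phi$, and hence
\begin{equation}\label{eq:BL}
  \varrho^2\Box=\d_r\mu\d_r-F\d_\phi^2-A
\end{equation}
in the coordinates $(t,r,\phi,\theta)$, wherever $\mu\neq0$.
In the coordinates $(t_*,r,\phi_*,\theta)$, this becomes
\begin{equation}\label{eq:star}
  \varrho^2\Box=\d_r\mu\d_r+\big(2fk\d_r+(fk)'\big)\d_\phi-\frac{1-f^2}\mu k^2\d_\phi^2-A .
\end{equation}
Norms and inner products without subscript are those of $L^2(S^2)$.

The following is \cite[Theorem~3.2(a)]{PV25}, with $(\xi_t,\xi_\phi)=(-\Omega,1)$.

\begin{lemma}[Monotonicity]\label{le:F}
Let $\Lambda>0$ and $\Omega\in\R$.
There is an $r_0\in[r_e,r_c]$ such that $(r-r_0)F'(r)>0$ for all $r\in(r_e,r_c)\setminus\{r_0\}$.
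If $\Omega\in[\Omega_c,\Omega_e]$, then $r_0$ is the zero of $k$, that is, $\Omega=a/(r_0^2+a^2)$.
\end{lemma}

For $\Lambda=0$ we only use $\Omega=0$.
Then $F=a^2/\mu$ has negative derivative and tends to zero, which corresponds to $r_0=\infty$.

Let $P=\Box+W$ act on functions, one-forms or symmetric two-tensors, where $W$ is a smooth complex endomorphism, invariant under $\d_t$ and $\d_\phi$.
If $\Lambda=0$, we assume that $W+z$ and all its derivatives are $O(r^{-1})$, for some constant $z\geq0$.
For $T_\Omega$-invariant $v$, put
\[
  P_\Omega(\s)v:=e^{i\s t_*}P\big(e^{-i\s t_*}v\big).
\]

\begin{thm}[The Fredholm property]\label{thm:Fredholm}
If $\Lambda>0$, let $\Omega\in[\Omega_c,\Omega_e]$ and $C_0>0$. If $\Lambda=0$, let $\Omega=C_0=0$.
There is an $s_0$ such that the following holds for $s\geq s_0$ and $\Im\s>-C_0$.
\begin{enumerate}
\item[(a)] The operators
\[
  P_\Omega(\s):\{v\in H^s\mid P_\Omega(\s)v\in H^{s-1}\}\to H^{s-1}
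\]
form an analytic Fredholm family, invertible for large $\Im\s$.
In particular, the index is zero and the inverse is meromorphic.
\item[(b)] If $v\in H^{s_0}$ and $P_\Omega(\s)v\in H^{s-1}$, then $v\in H^s$.
\item[(c)] If $\Lambda>0$, $P=\Box$ acts on functions and $C_0$ is small, one can take $s_0=1$, and
\begin{equation}\label{eq:uniform}
  \|v\|_{H^1}\leq C\big(\|P_\Omega(0)v\|_{L^2}+\|v\|_{L^2}\big)
\end{equation}
on the domain of $P_\Omega(0)$, with $C$ independent of $\Omega\in[\Omega_c,\Omega_e]$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\Lambda>0$ and scalar $P$, part (a) is \cite[Theorem~2.1]{PV25}, extended to all $r_0\in[r_e,r_c]$ in \cite{PV24}.
We go through the argument in order to obtain the remaining assertions.

In the exterior, the principal symbol of $-\varrho^2P_\Omega(\s)$ is the scalar
\[
  q=\mu\xi_r^2-F\xi_\phi^2+q_A ,
\]
where the symbol $q_A$ of $A$ is positive definite, since $a\Omega<1$.
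On the characteristic set we therefore have $\xi_\phi\neq0$, and $F$ has a positive lower bound there.
Thus this set stays away from $r=r_0$. For $\Lambda=0$, it lies over a bounded region.
Wherever $\mathrm H_qr=0$, we have $\mathrm H_q^2r=2\mu F'\xi_\phi^2$, which has the sign of $r-r_0$.
Hence no bicharacteristic is trapped.
As in \cite[Lemmas~2.4 and 2.5]{PV25}, the conormal bundles of the horizons are sources and sinks, and every other bicharacteristic tends to one of them in one direction and reaches $\d X$ in the other.

We may thus combine elliptic estimates, propagation of singularities, the radial point estimates \cite[Propositions~2.3 and 2.4]{V13}, and energy estimates near the spacelike boundary \cite[Section~2.1]{HV15}.
They give (b) and
\begin{equation}\label{eq:semi}
  \|v\|_{H^s}\leq C\big(\|P_\Omega(\s)v\|_{H^{s-1}}+\|\chi v\|_{H^{s-1}}\big),
\end{equation}
with $\chi$ of compact support, as well as the dual estimate for the adjoint.
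The radial point estimates require $s$ to exceed a threshold at each horizon.
For functions, it has the form $\frac12-\beta\Im\s$ with $\beta>0$.
For tensors, the lower order terms shift it by a constant, see \cite{V13,HV18}.
The radial sets do not depend on $\Omega$, and the estimates are stable under perturbations of the operator \cite[Section~2.7]{V13}.
Compactness of $[\Omega_c,\Omega_e]$ then gives (c).

If $\Lambda=0$, we also need an estimate near infinity.
There $P_0(\s)$ differs from $\Delta_{\R^3}+\s^2-z$ by a second order operator whose coefficients are $O(r^{-1})$ with all derivatives.
For $\Im\s>0$ we have $\s^2-z\notin[0,\infty)$, so the constant coefficient operator is an isomorphism $H^{s+1}(\R^3)\to H^{s-1}(\R^3)$.
For fields supported in $r\geq R$, with $R$ large, the difference can be absorbed, and likewise for the adjoint.
Cutting off to this region produces a compactly supported error in the elliptic set, so \eqref{eq:semi} and (b) still hold.

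The two estimates imply the Fredholm property, and the domain does not depend on $\s$.
Finally, the $H^s\times H^{s-1}$ norm of the Cauchy data of a solution of $Pu=0$ grows at most like $e^{C_st_*}$.
For $\Im\s>C_s$, this gives injectivity. It also gives surjectivity, by Duhamel's formula from $t_*=-\infty$.
\end{proof}

For the massless equation we use the following result of Hintz.

\begin{thm}[{\cite[Theorems~1.1 and 1.4]{H26b}}]\label{thm:Hintz}
Let $\Lambda>0$.
The only modes of $\Box$ with $\Im\s\geq0$ are the constants.
Moreover, there is an $\e>0$ such that, if $\Box u\in e^{-\e t_*}H^1(\M)$ and $u$ vanishes for $t_*\ll0$, then $u$ differs from a constant by an element of $e^{-\e t_*}H^1(\M)$.
\end{thm}

\begin{cor}\label{cor:G}
Let $\Lambda>0$ and $\Omega\in[\Omega_c,\Omega_e]$.
On $T_\Omega$-invariant functions with mean zero in $\phi_*$, the operator $\Box$ has an inverse $G_\Omega$.
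It is bounded $L^2\to H^1$ uniformly in $\Omega$, and it is norm continuous in $\Omega$ as an operator on $L^2$.
\end{cor}

\begin{proof}
The functions of mean zero form an invariant subspace for the whole family in Theorem~\ref{thm:Fredholm}, so the index on it is zero.
An element of the kernel is smooth, and its $j$-th Fourier component in $\phi_*$, if non-zero, is a mode with real frequency $j\Omega$.
Hence the kernel is trivial by Theorem~\ref{thm:Hintz}.

If the bound were not uniform, there would be $\Omega_n\to\Omega$ and $h_n\to0$ in $L^2$ with $\|G_{\Omega_n}h_n\|_{H^1}=1$.
By \eqref{eq:uniform} and Rellich's theorem, a subsequence of $G_{\Omega_n}h_n$ would converge in $L^2$ to a non-zero element of the kernel in $H^1$, a contradiction.
The same compactness shows that $G_{\Omega_n}h_n\to G_\Omega h$ in $L^2$ whenever $\Omega_n\to\Omega$ and $h_n\rightharpoonup h$ weakly. This implies the norm continuity.
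\end{proof}

\begin{lemma}[Uniqueness beyond the horizons]\label{le:beyond}
Let $\Omega\in\R$ and $\s\in\C$.
Let $u=e^{-i\s t_*}v$ be a smooth function with $T_\Omega v=0$ and $|\Box u|\leq C|u|$.
If $u$ vanishes in the exterior, then $u=0$.
\end{lemma}

\begin{proof}
On a component of $\{\mu<0\}$, use the coordinates $(t,r,\phi,\theta)$ and put $w:=u|_{t=0}$.
Since $\Phi$ and $\Psi$ are only logarithmically singular, $w$ vanishes to infinite order at the horizon.
By \eqref{eq:metric},
\[
  \big|(\mu\d_r)^2w-k^2\d_\phi^2w+|\mu|Aw\big|\leq C\big(|w|+(|k|+|\mu|)|\d_\phi w|\big).
\]
Consider
\[
  \E:=\|\mu\d_rw\|^2+k^2\|\d_\phi w\|^2+|\mu|\langle Aw,w\rangle+\|w\|^2 .
\]
The functions $k$ and $1-a\Omega\sin^2\theta$ have no common zero, so $|\mu|\|\d_\phi w\|^2\leq C\E$.
It follows that $|\mu\E'|\leq C\E$.
As $\E$ vanishes to infinite order at a simple zero of $\mu$, Gr\"onwall's inequality gives $\E=0$.
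\end{proof}

\section{Growing modes}\label{sec:modes}

Here we prove Theorem~\ref{thm:modes}.
The limit $\Lambda\to0$ is singular, since $r_c\to\infty$. For $\Im\s>0$, however, the far region is controlled by a coercive estimate which is uniform in $\Lambda$.

A function $e^{-i\s t+im\phi}R(r)\Theta(\theta)$ solves $\Box u=\nu u$ if, for some $\lambda\in\C$,
\begin{gather}
  -\frac1{\sin\theta}(c\sin\theta\,\Theta')'+\Big(\frac{b^2(m-a\s\sin^2\theta)^2}{c\sin^2\theta}+\nu a^2\cos^2\theta\Big)\Theta=\lambda\Theta,\label{eq:angular}\\
  (\mu R')'+\Big(\frac{b^2((r^2+a^2)\s-am)^2}\mu-\nu r^2-\lambda\Big)R=0.\label{eq:radial}
\end{gather}
We require $e^{im\phi}\Theta$ to be smooth on $S^2$.
At a horizon $r=r_h$, the exponents of \eqref{eq:radial} are $\pm\kappa_h$, where
\[
  \kappa_h=-ib\,\frac{(r_h^2+a^2)\s-am}{|\mu'(r_h)|},
\]
and $\Re\kappa_h>0$ if $\Im\s>0$.
The Frobenius solution with exponent $\kappa_h$ is the one which extends smoothly across the future horizon.

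The main theorem of \cite{SR14} states that, for $\Lambda=0$ and $0<a<M$, there is a non-empty open set of $\nu>0$ with a non-zero solution of this form which has $\Im\s>0$, is smooth at the future event horizon, and decays exponentially as $r\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
Fix such a $\nu$, and let $\s_0,m,\lambda_0$ be the parameters of the solution.
We take $(\s,\lambda)$ near $(\s_0,\lambda_0)$ and $\Lambda\geq0$ small.
The normalized Frobenius solution $R_e$ with exponent $\kappa_e$ is holomorphic in $(\s,\lambda)$ and continuous in $\Lambda$.

Let $r_1$ be large.
Define $x\in[0,\infty)$ on $[r_1,r_c)$ by $\md x=b(r^2+a^2)\mu^{-1}\md r$ and $x(r_1)=0$, and put $w:=\sqrt{r^2+a^2}\,R$.
Then \eqref{eq:radial} takes the form
\[
  -\d_x^2w+(U_0+U_1-\s^2)w=0,
\]
where
\begin{align*}
  U_0&=\frac{\nu r^2\mu}{b^2(r^2+a^2)^2}\in[0,\nu],\\
  U_1&=\frac{\lambda\mu}{b^2(r^2+a^2)^2}+\s^2-\Big(\s-\frac{am}{r^2+a^2}\Big)^2+\frac{\d_x^2\sqrt{r^2+a^2}}{\sqrt{r^2+a^2}} .
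\end{align*}
Since $\Lambda r^2\leq3$ in the exterior, $|U_1|\leq Cr_1^{-2}$ with $C$ independent of $\Lambda$.
The quadratic form
\[
  \mathfrak q(w):=\int_0^\infty|\d_xw|^2+(U_0+U_1-\s^2)|w|^2\,\md x
\]
therefore satisfies
\[
  -\Im\big(\bar\s\,\mathfrak q(w)\big)\geq\Im\s\int_0^\infty|\d_xw|^2+|\s|^2|w|^2\,\md x-Cr_1^{-2}\int_0^\infty|w|^2\,\md x .
\]
Fix $r_1$ so that the right hand side controls the $H^1$ norm.
By the Lax--Milgram lemma, there is a unique solution $w\in H^1(0,\infty)$ with $w(0)=1$.
It is holomorphic in $(\s,\lambda)$ and uniformly bounded in $H^1$.
As $\Lambda\to0$, the coefficients converge locally uniformly.
By weak compactness and uniqueness, $w$ converges in $C^1_{\mathrm{loc}}[0,\infty)$ to the solution for $\Lambda=0$, uniformly in $(\s,\lambda)$.

Let $R_c$ be the corresponding solution of \eqref{eq:radial}.
If $\Lambda>0$, square integrability of $w$ selects the exponent $\kappa_c$.
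If $\Lambda=0$, the equation shows that all derivatives of $w$ are square integrable.
Let $W_\Lambda(\s,\lambda)$ be the Wronskian of $R_e$ and $R_c$ at $r_1$.
In both cases, we obtain a mode if $W_\Lambda(\s,\lambda)=0$ and $\lambda$ is an eigenvalue of \eqref{eq:angular}.

The operator in \eqref{eq:angular} is the restriction of an elliptic operator on $S^2$ which depends analytically on $(\s,\Lambda)$.
Its eigenvalues $\lambda_1,\dots,\lambda_n$ near $\lambda_0$, counted with algebraic multiplicity, are thus the roots of a monic polynomial with analytic coefficients.
Consequently
\[
  \mathcal W_\Lambda(\s):=\prod_{l=1}^nW_\Lambda\big(\s,\lambda_l(\s,\Lambda)\big)
\]
is holomorphic near $\s_0$ and converges uniformly to $\mathcal W_0$ as $\Lambda\to0$. Its zeros are frequencies of modes.
We have $\mathcal W_0(\s_0)=0$, and $\mathcal W_0\not\equiv0$ because the frequencies of growing modes are discrete, by Theorem~\ref{thm:Fredholm}.
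Hurwitz's theorem now provides a zero of $\mathcal W_\Lambda$ with $\Im\s>0$ for all small $\Lambda$.
\end{proof}

\section{Non-linear instability}\label{sec:instability}

We turn to Theorem~\ref{thm:instability}.
Following Grenier's scheme \cite{G00}, we first solve \eqref{eq:EKG} to infinite order at $t_*=-\infty$. We then remove the error by energy estimates, in the spirit of the scattering construction in \cite{DHR24}.
The point which needs care is that the frequencies generated by the non-linearity may be resonances of the gauge fixed equation, or of the equation which propagates the gauge.

Write
\begin{align*}
  E(g,\psi)&:=\Ric(g)-\Lambda g-\md\psi\otimes\md\psi-V(\psi)g,\\
  S(g,\psi)&:=\Box_g\psi-V'(\psi).
\end{align*}
Let $B_gh:=\operatorname{div}_gh-\frac12\md\operatorname{tr}_gh$, and let $\delta_g^*$ be the symmetrized covariant derivative on one-forms.
The second Bianchi identity gives
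\begin{equation}\label{eq:Bianchi}
  B_gE(g,\psi)=-S(g,\psi)\,\md\psi
\end{equation}
for all $(g,\psi)$.
We drop the subscript when $g=g_0$.
The linearization of $(E,S)$ at $(g_0,0)$ is $(h,\varphi)\mapsto(E'h,(\Box-\nu)\varphi)$, where
\begin{equation}\label{eq:linear}
  E'=L+\delta^*B,\qquad BE'=0,\qquad 2B\delta^*=\Box+\Lambda,
\end{equation}
and $-2L$ is the sum of $\Box$ and a curvature endomorphism.
Theorem~\ref{thm:Fredholm} thus applies to $\Box-\nu$, $-2L$ and $2B\delta^*$.

Fix $\Omega$ as in that theorem and write $T:=T_\Omega$.
For $\Im\s>0$, let $\Q(\s)$ be the space of finite sums
\[
  \sum_lt_*^le^{-i\s t_*}v_l,\qquad \mathcal L_Tv_l=0,\quad v_l\in H^\infty ,
\]
with the tensor type understood from the context.

\begin{prop}\label{prop:solve}
Let $\Im\s>0$.
Then $\Box-\nu$ maps $\Q(\s)$ onto $\Q(\s)$, and $E'$ maps $\Q(\s)$ onto $\Q(\s)\cap\ker B$.
\end{prop}

The proof is given at the end of the section.

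\begin{proof}[Proof of Theorem~\ref{thm:instability}, assuming Proposition~\ref{prop:solve}]\

\noindent\textbf{Step 1:} \emph{The formal solution.}
Let $\Q_n$ consist of the real fields which are finite sums of elements of spaces $\Q(\s)$ with $\Im\s=n\gamma$.
The multilinear terms in the Taylor expansion of $(E,S)$ at $(g_0,0)$ map $\Q_{n_1}\times\dots\times\Q_{n_l}$ to $\Q_{n_1+\dots+n_l}$.
We look for formal power series in an auxiliary variable $\e$,
\[
  g=g_0+\sum_{n\geq2}\e^nh_n,\qquad \psi=\sum_{n\geq1}\e^n\psi_n,\qquad h_n,\psi_n\in\Q_n ,
\]
starting with $\psi_1:=\Re u_0$.

Let $n\geq2$, and suppose that the terms of order less than $n$ have been chosen so that their sum satisfies
\[
  (E,S)=\e^n(E_n,S_n)+O(\e^{n+1}).
\]
Then $E_n,S_n\in\Q_n$.
The right hand side of \eqref{eq:Bianchi} is $O(\e^{n+1})$, so $BE_n=0$.
Components with different frequencies are linearly independent, and hence each component of $E_n$ lies in $\ker B$.
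Applying Proposition~\ref{prop:solve} to each of them and taking real parts, we find $h_n,\psi_n\in\Q_n$ with
\[
  E'h_n=-E_n,\qquad (\Box-\nu)\psi_n=-S_n .
\]
This completes the induction.

\noindent\textbf{Step 2:} \emph{Summation.}
Let $\chi\in C^\infty(\R)$ equal $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$.
Choose $\tau_n\to\infty$ so quickly that $\chi(t_*+\tau_n)(h_n,\psi_n)$ and its first $n$ time derivatives have $H^n$ norm at most $2^{-n}e^{(n-1)\gamma t_*}$.
Put
\[
  (\tilde g,\tilde\psi):=(g_0,\psi_1)+\sum_{n\geq2}\chi(t_*+\tau_n)(h_n,\psi_n).
\]
For sufficiently negative $t_*$, this pair satisfies \eqref{eq:ancient} and $\tilde g$ is Lorentzian.
By Taylor's theorem, $E(\tilde g,\tilde\psi)$ and $S(\tilde g,\tilde\psi)$ are \emph{flat}. By this we mean that each time derivative is $O(e^{Nt_*})$ in $H^s$ as $t_*\to-\infty$, for all $N$ and $s$.

\noindent\textbf{Step 3:} \emph{The gauge fixed equation.}
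Define the one-form
\[
  \Upsilon_\alpha:=g_{\alpha\beta}g^{\kappa\lambda}\big(\Gamma(g)^\beta_{\kappa\lambda}-\Gamma(\tilde g)^\beta_{\kappa\lambda}\big)
\]
and consider the system
\begin{equation}\label{eq:gauged}
  E(g,\psi)-\delta_g^*\Upsilon=0,\qquad S(g,\psi)=0 .
\end{equation}
In terms of $U:=(g-\tilde g,\psi-\tilde\psi)$, it is a quasilinear wave equation
\[
  g^{\alpha\beta}\d_\alpha\d_\beta U=N(t_*,x,U,\d U)+\mathcal F .
\]
Here $\mathcal F$ is flat and $N(t_*,x,0,0)=0$. The coefficients and all their derivatives are bounded, for $t_*$ sufficiently negative and $(U,\d U)$ small.

Put $e_s:=\|U\|_{H^{s+1}}+\|\d_tU\|_{H^s}$.
There is an $\eta>0$ such that, as long as $e_4\leq\eta$ and $t_*$ is sufficiently negative, the level sets of $t_*$ and the boundary $\d\M$ are uniformly spacelike for $g$.
No boundary condition is then needed, and the boundary terms in the energy estimates have the favorable sign.
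The standard energy and Moser estimates show that the solution $U_\tau$ with zero Cauchy data at $t_*=\tau$ satisfies
\begin{equation}\label{eq:energy}
  e_s(t)\leq C_s\int_{-\infty}^te^{C_s(t-t')}\|\mathcal F(t')\|_{H^s}\,\md t'
\end{equation}
for all $s\geq4$, as long as $e_4\leq\eta$.
The constants do not depend on $\tau$, and the integral converges because $\mathcal F$ is flat.

Choose $t_0$ so that the right hand side with $s=4$ is less than $\eta/2$ for $t\leq t_0$.
By local existence and continuity, $U_\tau$ exists on $[\tau,t_0]$ and satisfies \eqref{eq:energy} there.
Higher time derivatives are controlled by the equation.
As $\tau\to-\infty$, a subsequence converges locally smoothly to a flat solution $U$ on $(-\infty,t_0]\times X$.

\noindent\textbf{Step 4:} \emph{Removing the gauge.}
By \eqref{eq:Bianchi} and \eqref{eq:gauged}, we have $B_g\delta_g^*\Upsilon=0$.
This is a homogeneous linear wave equation for $\Upsilon$ with bounded coefficients.
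The energy of $\Upsilon$ at time $t$ is therefore at most $Ce^{C(t-\tau)}$ times its energy at any earlier time $\tau$.
Since $\Upsilon$ is flat, letting $\tau\to-\infty$ gives $\Upsilon=0$.
Hence $(g,\psi)$ solves \eqref{eq:EKG}, and \eqref{eq:ancient} holds.

For the last assertion, Lemma~\ref{le:beyond} provides an $x_0$ with $r_e<r(x_0)<r_c$ and $u_0(0,x_0)\neq0$.
We apply the construction to the multiple of $u_0$ with $u_0(0,x_0)=1$.
Then $\Re u_0(t_*,x_0)=e^{\gamma t_*}$ along a sequence $t_*\to-\infty$.
By \eqref{eq:ancient}, $\e_0:=|\psi(t',x_0)|>0$ for some $t'\leq t_0$.
The time translates of the restrictions of $(g,\psi)$ to $[t'-n,t']\times X$ are the required solutions.
\end{proof}

It remains to solve the linear equations.
The duality with Killing vector fields used below is classical; see \cite{H24} for its role in the linearized Einstein equation with sources.

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
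The operator $D:=\mathcal L_T+i\s$ commutes with all operators in \eqref{eq:linear}.
It maps $\Q(\s)$ onto itself, and its kernel $\Q^0(\s)\cong H^\infty$ consists of the fields without powers of $t_*$.

\noindent\textbf{Step 1:} \emph{Wave operators.}
Let $P$ be as in Theorem~\ref{thm:Fredholm}.
The elements of $\Q(\s)$ are the residues at $\zeta=\s$ of $e^{-i\zeta t_*}v(\zeta)$, with $v$ meromorphic and $H^\infty$-valued.
Such a residue vanishes identically if and only if $v$ is holomorphic at $\s$.
In this representation, $P$ acts as $P_\Omega(\zeta)$ and $D$ acts as $-i(\zeta-\s)$.
Since $P_\Omega(\zeta)^{-1}$ is meromorphic, $P$ maps $\Q(\s)$ onto itself.
Moreover, if $P_\Omega(\zeta)^{-1}$ has a pole of order $N\geq0$ at $\s$, then $D^N$ annihilates $\Q(\s)\cap\ker P$.
The first claim follows by taking $P=\Box-\nu$.

\noindent\textbf{Step 2:} \emph{$B$ maps $\Q^0(\s)$ onto $\Q^0(\s)$.}
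The range contains that of $B\delta^*$, which is closed and of finite codimension in $H^\infty$ by Theorem~\ref{thm:Fredholm}(a) and (b).
The range is therefore closed, and it suffices to show that a continuous functional annihilating it is zero.

Such a functional is given by a distribution $\xi$ on $\R^3$, supported in $X$.
Extend the metric to $\R\times X'$, where $X'$ is a slightly larger open set containing $X$, and extend $\xi$ to be $T$-invariant.
The distributional one-form $Y:=e^{i\s t_*}\xi$ then solves the transposed equation
\[
  \delta^*Y-\tfrac12(\operatorname{div}Y)g_0=0\quad\text{on }\R\times X'.
\]
Taking the trace gives $\operatorname{div}Y=0$, so $Y$ is Killing.
In particular, $\nabla\nabla Y$ is a contraction of $Y$ with the curvature.
Thus $Y$ is smooth and determined by its $1$-jet at any point.
It vanishes outside $\M$, and hence $Y=0$.

\noindent\textbf{Step 3:} \emph{$D$ maps $\Q(\s)\cap\ker B$ onto itself.}
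Let $Bh=0$, and choose $h_1\in\Q(\s)$ with $Dh_1=h$.
Then $DBh_1=0$, so by Step~2 there is an $h_2\in\Q^0(\s)$ with $Bh_2=Bh_1$.
The tensor $h_1-h_2$ lies in $\ker B$, and $D(h_1-h_2)=h$.

\noindent\textbf{Step 4:} \emph{Conclusion.}
By Step~1, there is an $N$ such that $D^N$ annihilates $\Q(\s)\cap\ker B\delta^*$.
Given $w\in\Q(\s)\cap\ker B$, Step~3 lets us write $w=D^Nw_1$ with $Bw_1=0$.
By Step~1, we can solve $Lh_1=w_1$ in $\Q(\s)$.
Now \eqref{eq:linear} gives
\[
  B\delta^*(Bh_1)=BE'h_1-Bw_1=0 .
\]
Thus $h:=D^Nh_1$ satisfies $Bh=0$, and $E'h=Lh=w$.
\end{proof}

\section{Rotating waves}\label{sec:waves}

In this section $\Lambda>0$, and we prove Theorem~\ref{thm:saturation}.
The following proposition confines the angular velocity to the interior of the interval covered by Corollary~\ref{cor:G}.

\begin{prop}\label{prop:window}
Let $V\in C^\infty(\R;\R)$ be arbitrary, and let $u$ be a rotating wave of \eqref{eq:NLW} with angular velocity $\Omega\in\R$.
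Then $\Omega_c<\Omega<\Omega_e$, and \eqref{eq:flux} holds.
\end{prop}

We prove it last, and first draw its consequences for the linear equation.

\begin{lemma}[Location of the frequencies]\label{le:location}
There is a constant $C_1>\Omega_e$ with the following property.
Let $z\geq0$, and let $u$ be a mode of $\Box-z$ with frequency $\s$ and azimuthal number $j\geq0$.
If $\Im\s>0$, then $|\s|<C_1j$, so that $j\neq0$.
If $\s\in\R$ and $j>0$, then $j\Omega_c<\s<j\Omega_e$.
\end{lemma}

\begin{proof}
In the second case, $\Re u$ is a rotating wave for the potential $zu^2/2$, with $\Omega=\s/j$, and Proposition~\ref{prop:window} applies.

The first case is a version of Howard's semicircle theorem \cite{Ho61}.
Since $\mu<r^2+a^2$, the level sets of $t$ in the exterior are spacelike, and
\[
  g_0^{-1}=-\alpha^2(\d_t+\varpi\d_\phi)^2+h^{-1},\qquad
  \varpi=\frac{a\big(c(r^2+a^2)-\mu\big)}{c(r^2+a^2)^2-\mu a^2\sin^2\theta},
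\]
where $h$ is the induced metric.
The function $\varpi$ is bounded, and $\alpha^2=O(\mu^{-1})$.
Put $w:=u|_{t=0}$, which is non-zero by Lemma~\ref{le:beyond}.
As $\Phi\to+\infty$ logarithmically at both horizons, $w$, $\mu\d_rw$ and the angular derivatives of $w$ are $O(\mu^\e)$ for some $\e>0$.
Integrating by parts with respect to $\varrho^2\sin\theta\,\md r\,\md\theta\,\md\phi$, we get
\[
  \int\alpha^2(\s-j\varpi)^2|w|^2=\int|\md w|_h^2+z|w|^2\geq0 .
\]
Denote by $[\,\cdot\,]$ the average with weight $\alpha^2|w|^2$.
The imaginary part gives $\Re\s=j[\varpi]$, and the real part then gives $|\s|^2\leq j^2[\varpi^2]$.
\end{proof}

For $j\geq1$, let $L^2_j\subset L^2(X)$ be the subspace where $\d_\phi=ij$.
Let $G_j(\s)$ be the inverse of $v\mapsto e^{i\s t_*}\Box(e^{-i\s t_*}v)$, acting on $\d_t$-invariant $v$ in this subspace.
The latter operator is the restriction of $P_\Omega(\s-j\Omega)$, with $P=\Box$.
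By Theorems~\ref{thm:Fredholm} and \ref{thm:Hintz}, $G_j(\s):L^2_j\to H^1$ is therefore holomorphic near $\{\Im\s\geq0\}$.
We have $G_\Omega=G_j(j\Omega)$ on $L^2_j$, so Corollary~\ref{cor:G} yields
\begin{equation}\label{eq:highj}
  \|G_j(j\Omega)\|_{L^2\to L^2}\leq C/j,\qquad \Omega\in[\Omega_c,\Omega_e].
\end{equation}
The inclusion $H^1\subset L^2$ belongs to the Schatten class of order $4$.
The regularized determinant
\[
  d_j(\s,z):={\det}_4\big(1-zG_j(\s)\big),
\]
for which we refer to \cite[Chapter~9]{S05}, is thus holomorphic.
It vanishes exactly when $\Box-z$ has a mode with frequency $\s$ and azimuthal number $j$.
In particular, by Hurwitz's theorem, the set of $\nu$ with a growing mode is open.

We define $\mathcal N$ to be the set of $z\geq0$ for which $\Box-z$ has a mode with real frequency and non-zero azimuthal number.

\begin{lemma}\label{le:discrete}
Every bounded subset of $\mathcal N$ is finite.
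\end{lemma}

\begin{proof}
By Lemma~\ref{le:location} and \eqref{eq:highj}, only finitely many $j$ contribute to a bounded subset, so we may fix $j\geq1$.
Let $\Sigma\subset\C^2$ be the set of $(\s,z)$ such that $\Box-z$ has a mode with frequency $\s$ and azimuthal number $j$.
By Theorem~\ref{thm:Fredholm}, $\Sigma$ is locally the zero set of a holomorphic function, and its intersection with each line $\{z=\mathrm{const}\}$ is discrete.

Let $\bar\Sigma$ be the complex conjugate set, and let $Y$ be the set of non-isolated points of the analytic set $\Sigma\cap\bar\Sigma$.
Then $Y$ is closed, invariant under conjugation, and either empty or of pure dimension one.
The function $z$ is non-constant on each local branch of $Y$, and hence it is an open map on $Y$.
Thus
\[
  I:=\{z\geq0\mid(\s,z)\in Y\text{ for some }\s\}
\]
is open in $[0,\infty)$.
For $z\in I$, we can choose $\s$ with $\Im\s\geq0$, by the symmetry of $Y$. Then $|\s|<C_1j$ by Lemma~\ref{le:location}.
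It follows that $I$ is also closed.
Theorem~\ref{thm:Hintz} shows that $0\notin I$, so $I$ is empty.

Consequently, the real points of $\Sigma$ with $z\geq0$ are isolated points of $\Sigma\cap\bar\Sigma$.
For $z$ in a compact interval they form a compact set, again by Lemma~\ref{le:location}, and so there are finitely many of them.
\end{proof}

Consider the rectangle
\[
  \mathcal R:=[\Omega_c,\Omega_e]\times[0,1],
\]
with coordinates $(\Omega,\tau)$ and the standard orientation.

\begin{lemma}[Counting growing modes]\label{le:winding}
Let $\nu\notin\mathcal N$ and $j\geq1$, and let $n_j$ be the number of zeros of $d_j(\cdot,\nu)$ in $\{\Im\s>0\}$, counted with multiplicity.
Then $d_j(j\Omega,\tau\nu)$ does not vanish on $\d\mathcal R$, and its winding number along $\d\mathcal R$ is $-n_j$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the half disc $\{\Im\s\geq0,\ |\s|\leq C_1j\}$.
Split its oriented boundary into the segment $\Gamma_0:=[j\Omega_c,j\Omega_e]$ and the remaining closed arc $\Gamma_1$.
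The function $d_j$ has no zeros on $\Gamma_1\times[0,\nu]$, by Lemma~\ref{le:location}.
It has none on $\d\mathcal H\times\{\nu\}$, since $\nu\notin\mathcal N$, and it equals $1$ for $z=0$.
As cycles,
\[
  \d\big(\Gamma_0\times[0,\nu]\big)=\d\mathcal H\times\{0\}-\d\mathcal H\times\{\nu\}-\d\big(\Gamma_1\times[0,\nu]\big).
\]
The winding numbers of $d_j$ along the three cycles on the right are $0$, $n_j$ and $0$.
\end{proof}

The topological input is a finite dimensional form of the Fuller index, which underlies the global Hopf bifurcation theorem \cite{F67,AY78,IV03}.
We include a proof.

\begin{lemma}\label{le:topology}
Let $S^1$ act diagonally on $\C^n$ with weights $j_1,\dots,j_n\geq1$.
Let $\mathbb D$ be the closed unit disc, and let $\mathbb S\subset\C^n$ be the unit sphere.
Let $\mathsf A:\d\mathbb D\to\mathrm{GL}_n(\C)$ be a loop commuting with the action, and denote by $w_j$ the winding number of the determinant of its block of weight $j$.
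If $(p,y)\mapsto\mathsf A(p)y$ extends to a continuous equivariant map $\mathbb D\times\mathbb S\to\C^n\setminus\{0\}$, then
\[
  \sum_j\frac{w_j}j=0 .
\]
\end{lemma}

\begin{proof}
Both the hypothesis and the numbers $w_j$ are invariant under homotopies of $\mathsf A$.
We may thus assume that $\mathsf A=\operatorname{diag}(\alpha_1,\dots,\alpha_n)$, where $\alpha_l$ has winding number $m_l$ and $\sum_{j_l=j}m_l=w_j$.
We take $\alpha_l(p)=(p-p_l)^{m_l}$ if $m_l\geq0$ and $\alpha_l(p)=(\bar p-\bar p_l)^{-m_l}$ otherwise, with distinct interior points $p_l$.

The self-map of $\mathbb S$ obtained by normalizing $y\mapsto(y_1^{j_1},\dots,y_n^{j_n})$ intertwines the standard action with the given one.
Composing the extension with it, we get a nowhere vanishing section of the bundle
\[
  \mathcal O(j_1)\oplus\dots\oplus\mathcal O(j_n)\quad\text{over }\mathbb D\times\C\mathrm P^{n-1}.
\]
The rank and the dimension of the base both equal $2n$ over $\R$.
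On the boundary, this section is a positive multiple of the section $(\alpha_l(p)y_l^{j_l})_l$.
The indices of the zeros of the latter must therefore add up to zero.
Its zeros are the points $(p_l,[e_l])$ with $m_l\neq0$, where $e_l$ is the $l$-th basis vector, and their indices are $m_l\prod_{i\neq l}j_i$.
Dividing the sum by $\prod_ij_i$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saturation}, assuming Proposition~\ref{prop:window}]
We begin with (b).
By Lemma~\ref{le:location} and complex conjugation, we may assume $m\geq1$.
Let $\mathcal L\subset L^2(X;\R)$ consist of the functions which change sign under the rotation by $\pi/m$.
These have mean zero in $\phi_*$.
Taking the positive Fourier components, we identify $\mathcal L$ with the sum of the spaces $L^2_j$ for $j=m,3m,5m,\dots$, on which rotations act with weight $j$.
Since $V'$ is odd, it preserves $\mathcal L$.

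\noindent\textbf{Step 1:} \emph{The fixed point problem.}
For $p=(\Omega,\tau)\in\mathcal R$, $\rho\geq0$ and $v\in\mathcal L$, define
\[
  K(p,\rho,v):=\begin{cases}\tau G_\Omega\big(\rho^{-1}V'(\rho v)\big),&\rho>0,\\ \tau\nu G_\Omega v,&\rho=0.\end{cases}
\]
The map $v\mapsto\rho^{-1}V'(\rho v)$ is Lipschitz on $L^2$, uniformly in $\rho$, and is strongly continuous in $\rho\geq0$ by dominated convergence.
By Corollary~\ref{cor:G}, $K$ is continuous and maps $\mathcal R\times[0,\infty)\times\{\|v\|_{L^2}=1\}$ into a compact subset of $\mathcal L$.
It commutes with rotations.

Suppose that $v=K(p,\rho,v)$ with $\rho>0$ and $\|v\|_{L^2}=1$.
Then $u:=\rho v\in H^1$ solves $\Box u=\tau V'(u)$ with $T_\Omega u=0$.
As $V''$ is bounded, $V'(u)\in H^1$, so $u\in H^2$ by Theorem~\ref{thm:Fredholm}(b).
Since $X$ is three-dimensional, $V'$ preserves $H^s$ for $s\geq2$, and by induction $u$ is smooth.
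It is non-zero with mean zero in $\phi_*$, so it is a rotating wave for the potential $\tau V$.
In view of Proposition~\ref{prop:window}, it suffices to find such a fixed point with $\tau=1$.
Assume that there is none.

\noindent\textbf{Step 2:} \emph{A disc without fixed points.}
We claim that $K$ has no fixed point of norm one if $p\in\d\mathcal R$.
For $\rho=0$, this follows from Lemma~\ref{le:winding}.
For $\rho>0$, it is clear if $\tau=0$, it is our assumption if $\tau=1$, and it follows from Proposition~\ref{prop:window} if $\Omega\in\{\Omega_c,\Omega_e\}$.
Next, since $V'$ is bounded, there is a $\rho_0$ such that $\|K(p,\rho_0,v)\|_{L^2}\leq\frac12$ for all $p$ and $v$.
The set
\[
  \mathbb D:=\big(\d\mathcal R\times[0,\rho_0]\big)\cup\big(\mathcal R\times\{\rho_0\}\big)
\]
is a topological disc with boundary $\d\mathcal R\times\{0\}$.
By compactness, $\|v-K(p,\rho,v)\|_{L^2}$ has a positive lower bound for $(p,\rho)\in\mathbb D$ and $\|v\|_{L^2}=1$.

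\noindent\textbf{Step 3:} \emph{Reduction to finite dimensions.}
Let $\Pi_N$ be finite rank orthogonal projections on $\mathcal L$, each a sum of complex linear projections in the spaces $L^2_j$, which converge strongly to the identity.
They converge uniformly on compact sets.
For large $N$, the map
\[
  (p,\rho,v)\mapsto v-\Pi_NK(p,\rho,v)
\]
therefore has no zeros for $(p,\rho)\in\mathbb D$ and $v$ in the unit sphere of the range of $\Pi_N$.
On $\d\mathbb D$ it is complex linear in $v$, with blocks $1-\tau\nu\Pi_NG_j(j\Omega)$.
Lemma~\ref{le:topology} shows that the winding numbers $w_j$ of their determinants satisfy $\sum_jw_j/j=0$.

By \eqref{eq:highj}, there is a $j_0>m$, independent of $N$, such that $w_j=0$ for $j\geq j_0$.
For each $j<j_0$, we have $\Pi_NG_j(j\Omega)\Pi_N\to G_j(j\Omega)$ in the Schatten norm, uniformly in $\Omega$.
In finite dimensions, $\det_4$ and $\det$ differ by the exponential of a continuous function.
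For large $N$, the number $w_j$ thus equals the winding number of $d_j(j\Omega,\tau\nu)$, which is $-n_j$ by Lemma~\ref{le:winding}.
We arrive at
\[
  \sum_{\substack{j=m,3m,\dots\\ j<j_0}}\frac{n_j}j=0 .
\]
This is impossible, since all $n_j\geq0$ and $n_m\geq1$. Together with Lemma~\ref{le:discrete}, this proves (b).

We now prove (a).
Let $\chi_l(t_*)=\chi_0(t_*-l)$, $l\in\mathbb Z$, be a smooth partition of unity with $\chi_0$ supported in $(-1,1)$.
Put $J_l:=[l-1,l+1]\times X$ and $e_l:=\|\md u\|_{L^2(J_l)}$ for $l\geq1$.
Let $u_l$ be the forward solution of $\Box u_l=\chi_lV'(u)$.
The source has $L^2$ norm at most $C$ and $H^1$ norm at most $C(1+e_l)$.
The energy estimate, and Theorem~\ref{thm:Hintz} combined with the closed graph theorem, give
\[
  \|\md u_l\|_{L^2(J_n)}\leq C\min\big(e^{C(n-l)},\ e^{-\e(n-l)}(1+e_l)\big),
\]
while the left hand side vanishes for $l>n+1$.
Taking a weighted geometric mean, we bound it by $Ce^{-\e'(n-l)}(1+e_l)^\vartheta$, for some $\e'>0$ and $\vartheta<1$.

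With $\chi:=\sum_{l\geq1}\chi_l$, the difference $\chi u-\sum_{l\geq1}u_l$ is the forward solution with the compactly supported source $[\Box,\chi]u$.
Hence, for $n\geq2$,
\[
  e_n\leq C_ue^{-\e n}+C\sum_{l=1}^{n+1}e^{-\e'(n-l)}(1+e_l)^\vartheta ,
\]
where only $C_u$ depends on $u$.
The energy estimate also gives $e_{n+1}\leq C(1+e_n)$.
Since $\vartheta<1$, taking the maximum over $n\leq N$ shows that the sequence $(e_n)$ is bounded.
Its upper limit $e_\infty$ then satisfies $e_\infty\leq C(1+e_\infty)^\vartheta$, which proves (a).
\end{proof}

Finally, we prove Proposition~\ref{prop:window}.
It rests on unique continuation from the horizons, for a potential which is not axisymmetric.
Geometrically, Lemma~\ref{le:F} expresses the conditional pseudoconvexity of Ionescu and Klainerman \cite{IK09}.
The structure of \eqref{eq:BL} allows us to use Kato's monotonicity method \cite{K59} in place of a Carleman estimate.

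\begin{proof}[Proof of Proposition~\ref{prop:window}]\

\noindent\textbf{Step 1:} \emph{The flux.}
Multiply $\varrho^2\Box u=\varrho^2V'(u)$ by $\d_\phi u$ and integrate over $S^2$, using \eqref{eq:star}.
The terms without $r$-derivatives which involve $\d_\phi^2$, $A$ or $V'$ integrate to zero. We find that
\[
  \mathcal J:=\mu\langle\d_ru,\d_\phi u\rangle+fk\|\d_\phi u\|^2
\]
is independent of $r$.
Evaluating at the horizons gives
\begin{equation}\label{eq:J}
  \mathcal J=-k(r_e)\|\d_\phi u\|^2\big|_{r=r_e}=k(r_c)\|\d_\phi u\|^2\big|_{r=r_c},
\end{equation}
where $k(r_h)=b(r_h^2+a^2)(\Omega-\Omega_h)$ for $h=e,c$.
If $\mathcal J\neq0$, then $\Omega_e-\Omega$ and $\Omega-\Omega_c$ are non-zero and of the same sign.
Their sum is positive, so both are positive, and the proposition follows.

Suppose therefore that $\mathcal J=0$, and put $w:=\d_\phi u$.
Then $\Box w=V''(u)w$, where $V''(u)$ is smooth and bounded.
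We show that $w=0$, contrary to the definition of a rotating wave.

\noindent\textbf{Step 2:} \emph{Vanishing to infinite order.}
Let $r_h$ be a horizon with $k(r_h)\neq0$.
By \eqref{eq:J}, $w$ vanishes at $r=r_h$.
Assume that $\d_r^iw$ vanishes there for all $i<n$.
Applying $\d_r^{n-1}$ to the equation in the form \eqref{eq:star}, we obtain
\[
  \big(n\mu'+2fk\d_\phi\big)\d_r^nw=0\quad\text{at }r=r_h .
\]
Pairing with $\d_r^nw$ gives $n\mu'(r_h)\|\d_r^nw\|^2=0$.
Thus $w$ vanishes to infinite order at $r=r_h$.
This remains true for $w|_{t=0}$ in the coordinates $(r,\phi,\theta)$, which we use from now on.

\noindent\textbf{Step 3:} \emph{Continuation up to $r_0$.}
Let $r_0$ be as in Lemma~\ref{le:F}.
Between $r_h$ and $r_0$, put
\[
  s:=\Big|\int_{r_h}^r\mu^{-1/2}\,\md r\Big|,\qquad y:=\mu^{1/4}w .
\]
By that lemma, $\d_sF\leq0$.
We have
\[
  \mu^{1/4}\,\d_r\mu\d_rw=\d_s^2y+\Big(\frac{(\mu')^2}{16\mu}-\frac{\mu''}4\Big)y,
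\]
and $(\mu')^2/(16\mu)=1/(4s^2)+O(1)$ as $s\to0$.
Fix $s_1$ corresponding to a radius strictly between $r_h$ and $r_0$.
On $(0,s_1]$, equation \eqref{eq:BL} becomes
\[
  \d_s^2y+\frac1{4s^2}y-F\d_\phi^2y-Ay=Wy
\]
with a bounded function $W$.
For $N>0$, the function $y_N:=s^{-N-1/2}y$ then solves
\[
  \d_s^2y_N+\frac{2N+1}s\d_sy_N+\frac{N^2}{s^2}y_N-F\d_\phi^2y_N-Ay_N=Wy_N .
\]
Define
\[
  \E_N:=\|\d_sy_N\|^2+\frac{N^2}{s^2}\|y_N\|^2+F\|\d_\phi y_N\|^2-\langle Ay_N,y_N\rangle .
\]
Since $A$ does not depend on $s$,
\[
  \d_s\E_N=-\frac{4N+2}s\|\d_sy_N\|^2-\frac{2N^2}{s^3}\|y_N\|^2+(\d_sF)\|\d_\phi y_N\|^2+2\langle Wy_N,\d_sy_N\rangle ,
\]
which is non-positive on $(0,s_1]$ for all large $N$.
By Step~2, $\E_N\to0$ as $s\to0$, and hence $\E_N\leq0$.
As $F\geq0$, this implies
\[
  N^2s^{-2}\|y\|^2\leq\langle Ay,y\rangle
\]
for all large $N$, and so $y=0$.
We conclude that $w$ vanishes between $r_h$ and $r_0$.

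\noindent\textbf{Step 4:} \emph{Conclusion.}
If $k$ is non-zero at both horizons, then Step~3 applies on both sides of $r_0$.
If $k$ vanishes at one horizon, then $r_0$ is that horizon, and Step~3 applies from the other one.
In either case $w$ vanishes in the exterior, and Lemma~\ref{le:beyond} gives $w=0$ on $\M$.
\end{proof}

\end{document}
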